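# Triangulating Riemannian manifolds with thickness polynomial in the dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every closed Riemannian $m$-manifold has arbitrarily fine triangulations in which all simplices are regular, of one common size, up to a distortion $O(m^7)$. In particular their thickness is $\Omega(m^{-8})$, whereas the Delaunay construction of Boissonnat, Dyer and Ghosh guarantees $2^{-O(m^3)}$. The proof uses the Segal–Becker splitting of real K-theory to put the tangent bundle in a sparse form, and then builds a de Bruijn multigrid on the manifold. We also improve the Delaunay protection obtainable by perturbing a Euclidean net from $2^{-O(m^2)}$ to $2^{-O(m\log m)}$.

## 1. Introduction

The *thickness* of a Euclidean $m$-simplex is its smallest altitude divided by $m$ times its longest edge. It is at most $1/m$. A small simplex with vertices in a Riemannian manifold is filled in by the *centre-of-mass map*, which sends barycentric coordinates to the corresponding Riemannian centre of mass [Ka, DVW]. Its thickness is measured in normal coordinates at a vertex.

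How thick can a triangulation of an arbitrary manifold be?

### Previous results

Thickness bounds depending only on dimension go back to Whitney [Wh]. His construction was quantified in [BKW], with constants depending on the ambient dimension. Uniformly bi-Lipschitz triangulations are constructed in [Br, Bo].

Boissonnat, Dyer and Ghosh [BDG14] perturb any net in $\mathbb R^m$ so that its Delaunay simplices are thick and *protected*, meaning that no other point comes close to their circumspheres. For fixed net and perturbation parameters, their bounds on thickness and relative protection are $2^{-O(m^3)}$. They extended the method to closed Riemannian manifolds, again with thickness $2^{-O(m^3)}$ [BDG18]. Dyer, Vegter and Wintraecken [DVW, §1.3] ask for an improvement of this bound. On the flat torus, the Lovász local lemma gives $2^{-O(m^2)}$ [BDG15].

Polynomial thickness is known for special spaces, notably $\mathbb R^m$ with its Coxeter triangulations [CKW]. For general manifolds I know of no earlier bound better than exponential.

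### New results

Throughout, $m\ge2$, and $c,C$ denote positive absolute constants.

**Theorem 1.** For each $m$ there is $h_m>0$ with the following property. Let $M$ be a closed Riemannian $m$-manifold with $|\sec|\le1$ and injectivity radius at least $1$, and let $0<h\le h_m$. Then there is a finite simplicial complex $K$ with vertices in $M$ whose centre-of-mass map $H:|K|\to M$ is a homeomorphism. When the simplices of $K$ are made regular with edge length $h$,
$$c\,m^{-7}|u|\le |dH(u)|\le |u|$$
for every vector $u$ tangent to a simplex. Every simplex has thickness at least $c\,m^{-8}$.

Every closed Riemannian manifold satisfies the hypotheses after scaling. Hence the best thickness achievable on all $m$-manifolds is $m^{-\Theta(1)}$.

**Corollary 2.** Let $M\subset\mathbb R^q$ be a closed smooth $m$-dimensional submanifold. There are arbitrarily fine embedded complexes of straight simplices, with vertices on $M$ and thickness at least $c\,m^{-8}$, which the nearest-point projection maps homeomorphically onto $M$. The thickness bound is independent of $q$.

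These triangulations are not claimed to be Delaunay, and I give no explicit value for $h_m$. Whether polynomial *protection* can be achieved on every manifold is left open. For the perturbation problem of [BDG14], a separate argument gives the following.

**Theorem 3.** Let $0<\rho\le1/4$ and let $P\subset\mathbb R^m$ be finite and $4\rho$-separated. One can move each point by at most $\rho$ so that the resulting set $P'$ has the following property, with $\delta=(\rho/m)^{Cm}$. If an open ball $B(x,r)$ with $r\le2$ misses $P'$, then $\bar B(x,r+\delta)$ contains at most $m+1$ points of $P'$.

In the language of [BDG14], for $\rho_0\le\mu_0/4$ every $(\mu_0,\epsilon)$-net has a $\rho_0\epsilon$-perturbation that is $(\rho_0/m)^{Cm}\epsilon$-generic.

### The idea

Suppose vectors $v_s$ and covectors $\theta_s$ on $\mathbb R^m$ satisfy $x=\sum\theta_s(x)v_s$. Rounding the coefficients gives the points $\sum\lfloor\theta_s(x)+\omega_s\rfloor v_s$. For generic $\omega_s$, and under a sign condition, these are the vertices of a tiling by parallelepipeds. This is de Bruijn's multigrid method [dB].

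A tile is spanned by $m$ of the $v_s$ whose covectors are independent. Its shape does not depend on how close the hyperplane arrangement is to being degenerate. Exponentially small general-position margins therefore cost nothing in thickness.

Sections 2 and 3 construct fields $v_s,\theta_s$ on $M$ for which all possible tiles are well conditioned. Sections 4 and 5 glue the local multigrids. Section 6 proves Theorem 3.

We write $\sigma_{\min}(w_1,\dots,w_j)=\min_{|y|=1}|\sum y_iw_i|$. We use the local lemma [AS] in this form: finitely many events, determined by independent variables, can all be avoided with positive probability if each has probability at most $1/(e\Delta)$ and shares variables with at most $\Delta$ events, itself included.

## 2. Well-conditioned lines in stable bundles

A *cross* in a Euclidean space $W$ is a set of $\dim W$ mutually orthogonal lines through $0$. A finite set of lines through $0$ is *$\beta$-tame* if:

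* **(T1)** $W$ is an orthogonal sum of subspaces of dimension at most $10$, called *blocks*, and each line lies in a block.
* **(T2)** Every linearly independent family of unit vectors on these lines has $\sigma_{\min}\ge\beta$.

A *$\beta$-atlas* of a Euclidean vector bundle is a finite open cover $(U_\alpha)$ of the base, with a continuous field of crosses $Q_\alpha$ on each $U_\alpha$, such that $\bigcup_{\alpha:\,x\in U_\alpha}Q_\alpha(x)$ is $\beta$-tame for every $x$.

In Sections 2 and 3, $X$ is a finite connected simplicial complex of dimension at most $m$. Bundles are *stably isomorphic* if they have the same class in $\widetilde{KO}(X)$.

**Proposition 4.** Every real vector bundle over $X$ is stably isomorphic to a Euclidean bundle of positive rank that has a $(c/m)$-atlas.

### 2.1 Reduction to planes and one fixed cone

Let $\Gamma_k=O(2)^k\rtimes\Sigma_k\subset O(2k)$. A bundle with structure group $\Gamma_k$ is locally an orthogonal sum of $k$ plane bundles, which may be permuted globally.

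Let $Z$ be the Poincaré homology sphere with an open ball removed. It is a finite acyclic complex, and $\pi_1Z$ surjects onto $A_5\subset\Sigma_5\subset\Gamma_5$. This gives a map $Z\to B\Gamma_5$ and a flat bundle of rank $10$ on $Z$, whose coordinate axes form a cross field $Q_0$. The bundle is orientable, $Z$ is acyclic, and $BSO(10)$ is simply connected. So the bundle is trivial, by obstruction theory. Fix an orthogonal trivialization.

For $5\le k\le\infty$, form the mapping cone
$$Y_k=B\Gamma_k\cup\operatorname{Cone}(Z).$$
For finite $k$, the tautological bundle extends to a bundle $\nu_k$ on $Y_k$, equal to $\mathbb R^{10}\oplus\mathbb R^{2k-10}$ on the cone.

The next lemma is a form of the Segal–Becker theorem [Se73, Be]. We include Becker's transfer argument.

**Lemma 5.** Every real vector bundle over $X$ is stably isomorphic to $f^*\nu_k$ for some $k$ and some $f:X\to Y_k$.

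*Proof.* The inclusions $\Gamma_k\subset O(2k)$ form a symmetric monoidal functor under direct sum. By [Se74], group completion gives a map of spectra $\mathbf y\to\mathbf{ko}$ whose map of infinite loop spaces is
$$\Omega B\Big(\coprod_kB\Gamma_k\Big)\longrightarrow\Omega B\Big(\coprod_nBO(n)\Big)\simeq\mathbb Z\times BO .$$
The group-completion theorem [MS, RW] says that $B\Gamma_\infty\to\Omega_0^\infty\mathbf y$ is acyclic, that is, an isomorphism on homology with all local coefficients. The target has abelian fundamental group. The kernel on $\pi_1$ is therefore the commutator subgroup of $(\bigoplus\mathbb Z/2)\rtimes\Sigma_\infty$. This subgroup consists of the even permutations combined with evenly many sign changes, and it is the normal closure of $A_5$.

Since $Z$ is acyclic, $B\Gamma_\infty\to Y_\infty$ is also acyclic, with the same kernel. Uniqueness of the plus construction gives $\Omega_0^\infty\mathbf y\simeq Y_\infty$ under $B\Gamma_\infty$. The resulting map $Y_k\to BO$ classifies the stable class of $\nu_k$, because it does so on $B\Gamma_k$ and $Y_k/B\Gamma_k$ is contractible. By compactness of $X$, it remains to show that $\mathbf y^0(X)\to KO(X)$ is onto modulo trivial bundles.

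Let $\nu$ have even rank $2k$. Let $p:X'\to X$ be the bundle of unordered orthogonal decompositions of its fibres into planes. Then $p^*\nu$ has structure group $\Gamma_k$, so its class comes from $\mathbf y^0(X')$.

The fibre $O(2k)/\Gamma_k$ has Euler characteristic $1$. Indeed $\Gamma_k$ is the normalizer of a maximal torus, so this torus has exactly one fixed point. The Becker–Gottlieb transfer [BG] is a stable map $\mathrm{tr}:\Sigma^\infty X_+\to\Sigma^\infty X'_+$ such that $u=p\circ\mathrm{tr}$ acts on ordinary cohomology as multiplication by the Euler characteristic of the fibre. Hence $u$ is a stable equivalence, and
$$[\nu]=(u^{-1})^*\,\mathrm{tr}^*\,[p^*\nu].$$
The transformation $\mathbf y^0\to KO$ commutes with stable maps, so $[\nu]$ is in its image. ∎

### 2.2 Planes

**Lemma 6.** Consider a Euclidean plane bundle over a compact metric space $S$ of covering dimension at most $m$, with a cross field given near a closed set $S_0$. The bundle has a $(c/m)$-atlas in which only the given field occurs near $S_0$.

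*Proof.* The crosses in a plane form a circle of length $\pi/2$. Put $\phi=\pi/(8(m+2))$. Call a finite family of open sets $U_i$, with cross fields $Q_i$ on $\bar U_i$, *separated* if:

* each point lies in at most $m+1$ of the $\bar U_i$;
* $Q_i$ and $Q_j$ are more than $\phi$ apart on $\bar U_i\cap\bar U_j$ for $i\ne j$.

Suppose a separated family covers a closed set $A$. Let $A'$ be a closed subset of an open set $O$ on which the bundle is trivialized. On $O$ take $m+2$ constant crosses $Q'_j$ with equal spacing $4\phi$. Let $O_j$ be the open set of $x\in O$ at which $Q'_j$ is more than $\phi$ from every $Q_i(x)$ with $x\in\bar U_i$. Each $Q_i(x)$ excludes at most one $j$, so the $O_j$ cover $O$.

The sets $U_i$, $O_j$ and $S\setminus(A\cup A')$ cover $S$. By the dimension bound, this cover has an open shrinking whose closures lie in the original sets and have multiplicity at most $m+1$. This yields a separated family covering $A\cup A'$.

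Start with the given field, and with $A$ a small closed neighbourhood of $S_0$. Finitely many steps, all with $O\cap S_0=\emptyset$, cover $S$. Unit vectors on two lines at angle at least $\phi$ have $\sigma_{\min}\ge\sqrt2\sin(\phi/2)\ge\phi/2$. ∎

### 2.3 The cone

Let $t:Y_k\to[0,3]$ be the height on the cone, equal to $0$ on $B\Gamma_k$ and to $3$ at the apex. Regard $Q_0$ as a field of crosses in $\mathbb R^{10}$ on $\{0<t<3\}$.

**Lemma 7.** For an absolute constant $\beta_0>0$, the trivial bundle $\mathbb R^{10}$ over $\{t\ge1\}$ has a $\beta_0$-atlas in which only $Q_0$ occurs near $\{t=1\}$.

*Proof.* Embed this fixed compact polyhedron in a Euclidean space. For small $r$, take a maximal $r$-separated subset $\{z_j\}$ of $\{t\ge2\}$. Each $z_j$ is within $4r$ of at most $\Delta$ of these points, with $\Delta$ independent of $r$. Use $Q_0$ on $\{t<2\}$. On the balls $B(z_j,r)$ use constant crosses $Q'_j$, chosen independently and uniformly at random.

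For each $j$, list the lines of all $Q'_i$ with $|z_i-z_j|<2r$, together with those of $Q_0(z_j)$ if $t(z_j)<3$. Almost surely any ten of these lines are independent, since independent random subspaces are in general position. Let $A_j$ be the event that some ten of them have $\sigma_{\min}<2\beta_0$.

By rotation invariance, $\mathbb P(A_j)\to0$ as $\beta_0\to0$, uniformly in $j$ and $r$. Fix $\beta_0$ so small that the local lemma applies. Then take $r$ so small that the balls stay away from $\{t=1\}$, and that on balls meeting $\{t<2\}$ the variation of $Q_0$ changes these singular values by less than $\beta_0$. A choice avoiding all $A_j$ gives the atlas. ∎

*Proof of Proposition 4.* Take $f$ from Lemma 5. Over $X_1=\{t\circ f\le1\}$, the planes of $f^*\nu_k$ form a plane bundle on a $k$-sheeted covering space of $X_1$. That space has dimension at most $m$. Near $\{t\circ f=1\}$ each plane has a given cross, coming from $Q_0$ or from the coordinate axes of $\mathbb R^{2k-10}$.

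Apply Lemma 6 on the covering space. Near each point of $X_1$, choose one chart on each sheet and take the union of the $k$ crosses. Finitely many such charts form a $(c/m)$-atlas over $X_1$, with the planes as blocks.

Over $\{t\circ f\ge1\}$, pull back the atlas of Lemma 7 and add the coordinate axes of $\mathbb R^{2k-10}$. Near $\{t\circ f=1\}$ both atlases consist of the same single cross field, so they glue. ∎

## 3. Dual frames

We now remove the stabilization. We apply Proposition 4 to a complementary bundle and pass to the Gale dual.

**Proposition 8.** Let $E$ be a Euclidean bundle of rank $m$ over $X$. For some $n$ there are continuous bundle maps
$$\theta=(\theta_1,\dots,\theta_n):E\to\mathbb R^n,\qquad v=(v_1,\dots,v_n):\mathbb R^n\to E$$
with the following properties at every point, where $b=c\,m^{-3/2}\le 1$.

* **(F1)** $v\theta=\mathrm{id}$ and $\|v\|\le1$.
* **(F2)** At most $11m$ of the covectors $\theta_s$ are nonzero.
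* **(F3)** If $|I|=m$ and $(\theta_i)_{i\in I}$ is independent, then $\det(\theta_i(v_j))_{i,j\in I}>0$ and $\sigma_{\min}(v_i:i\in I)\ge b$.

We call $(\theta,v)$ a *dual frame*. No conditioning is required of the covectors.

We need a connectivity lemma, related to the connectivity of deleted products of a simplex [BSS]. Let $(w_a)$ be a finite family spanning an $N$-dimensional space $W$, with zeros and repetitions allowed. Let $T$ be a union of rays $[0,\infty)$, one for each $a$, glued at $0$. Map $T$ to $W$ by $(t,a)\mapsto tw_a$. Let $\mathcal X_n(W)\subset T^n$ be the open set of tuples whose images span $W$.

**Lemma 9.** For $n\ge N$, the space $\mathcal X_n(W)$ is $(n-N-1)$-connected.

*Proof.* If $N=0$, the space is contractible. If $n=N$, it is nonempty, as required. Otherwise put $d=n-N\ge1$ and use induction on $n$.

Let $F=\mathcal X_{n-1}(W)$ and $F_a=\mathcal X_{n-1}(W/\mathbb Rw_a)\supset F$. Our space is the union of the open set $F\times T$ and the pairwise disjoint open sets $F_a\times(0,\infty)$, where the last coordinate lies on ray $a$. It is therefore weakly equivalent to the union along $F$ of the mapping cylinders of the inclusions $F\to F_a$.

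By induction, $F$ is $(d-2)$-connected, and $F_a$ is $(d-1)$-connected if $w_a\ne0$. If $w_a=0$, then $F_a=F$. So every pair $(F_a,F)$ is $(d-1)$-connected. Choose $a_0$ with $w_{a_0}\ne0$. Up to weak equivalence, our space is obtained from $F_{a_0}$ by attaching cells of dimension at least $d$. ∎

*Proof of Proposition 8.* By Proposition 4 there is a bundle $\nu$ of rank $N\ge1$, with a $\beta$-atlas for $\beta=c/m$, such that $E\oplus\nu$ is stably trivial. Its rank $n=m+N$ exceeds $\dim X$, so it is trivial. Thus there is a bundle surjection $\psi:\mathbb R^n\to\nu$ with kernel isomorphic to $E$.

**Step 1. We deform $\psi$ through surjections until every column $\psi_s(x)$ lies on a line of the atlas at $x$.**

Subdivide $X$ so that each closed vertex star lies in a chart, and choose one such chart for each vertex. For $x$ in a simplex $\sigma$, let $\Lambda_\sigma(x)$ be the set of lines in the crosses chosen for the vertices of $\sigma$. Let $\mathcal X_\sigma(x)$ be the space of surjections $\mathbb R^n\to\nu_x$ whose columns lie on these lines. If $x$ lies in a face $\tau$ of $\sigma$, then $\mathcal X_\tau(x)\subset\mathcal X_\sigma(x)$.

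Over $\sigma$, the lines are spanned by continuous unit sections. By (T2), the least singular value of any subfamily is either $0$ or at least $\beta$. By continuity, which subfamilies are independent does not depend on $x\in\sigma$. Hence the $\mathcal X_\sigma(x)$ form a trivial bundle over $\sigma$. Its fibre is $(m-1)$-connected, by Lemma 9 applied to the two unit vectors on each distinct line.

The space of all surjections is homotopy equivalent to the Stiefel manifold $V_N(\mathbb R^n)$. It is $(m-1)$-connected, and its $\pi_m$ is generated by the fibre $S^m$ of $V_N(\mathbb R^n)\to V_{N-1}(\mathbb R^n)$. Choose a basis $w_1,\dots,w_N$ on lines of $\Lambda_\sigma(x)$. In this basis the generating sphere consists of the surjections with columns
$$(w_1,\dots,w_{N-1},\,y_0w_N,\dots,y_mw_N),\qquad y\in S^m.$$
It lies in $\mathcal X_\sigma(x)$. So the inclusion of $\mathcal X_\sigma(x)$ into the space of all surjections is $m$-connected.

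Since $\dim\sigma\le m$, a family of surjections over $\sigma$ that lies in $\mathcal X_\sigma$ over $\partial\sigma$ can be deformed into $\mathcal X_\sigma$ relative to $\partial\sigma$. Induction over skeleta, with homotopy extension, completes the step.

**Step 2. Definition of the frame.**

Write $\psi_s=t_sw_s$, where $t_s\ge0$ and $w_s$ is a unit vector on an atlas line, chosen arbitrarily if $t_s=0$. By compactness, we may multiply $\psi$ by a constant so that the columns with $t_s>1$ span at every point. Define continuous surjections $\zeta,\xi:\mathbb R^n\to\nu$ by their columns
$$\zeta_s=\min(t_s,1)\,w_s,\qquad \xi_s=\alpha_sw_s,\qquad\alpha_s=\max(t_s-1,0).$$
The purpose of this definition is that $\zeta_s$ is already a unit vector wherever $\xi_s\ne0$.

The map $\zeta$ is homotopic to $\psi$ through surjections, so $\ker\zeta\cong E$. Isomorphic Euclidean bundles are isometric, so we may take $E=\ker\zeta\subset\mathbb R^n$. The operator
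$$G=\xi\zeta^*=\sum_s\alpha_sw_sw_s^*$$
is positive definite. Therefore $\Pi=1-\zeta^*G^{-1}\xi$ is the projection onto $\ker\xi$ along $\operatorname{im}\zeta^*=E^\perp$.

Let $v$ be the orthogonal projection onto $E$, and let $\theta=\Pi|_E$. Then (F1) holds, $\theta v=\Pi$, and $\theta(E)=\ker\xi$.

**Step 3. Verification.**

Fix a point, with blocks $W_j$ as in (T1). The block $W_j$ contains $w_s$ for $\dim W_j+e_j$ indices $s$, where $e_j\ge0$ and $\sum e_j=m$. Since $\zeta$ is block diagonal, $\|\zeta\|\le\sqrt{m+10}$.

If $e_j=0$, the corresponding $\xi_s$ form a basis of $W_j$, so these coordinates vanish on $\ker\xi$. At most $\sum_{e_j>0}(10+e_j)\le11m$ coordinates remain. This proves (F2).

Suppose $|I|=m$ and $(\theta_i)_{i\in I}$ is independent. Then no nonzero vector of $\ker\xi$ is supported outside $I$, so $(\xi_s)_{s\notin I}$ is a basis. Write $\xi_I,\zeta_I$ for the columns indexed by $I$. Sylvester's determinant identity gives
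$$\det(\theta_i(v_j))_{i,j\in I}=\det(1-\zeta_I^*G^{-1}\xi_I)=\frac{\det(G-\xi_I\zeta_I^*)}{\det G}=\frac{\det\sum_{s\notin I}\alpha_sw_sw_s^*}{\det G}>0 .$$

Moreover, $(\zeta_s)_{s\notin I}$ is a basis of unit vectors on atlas lines, so it has $\sigma_{\min}\ge\beta$. Let $y$ be supported on $I$, and write $vy=y-\zeta^*z$. The coordinates outside $I$ give $|vy|\ge\beta|z|$. Hence
$$|y|\le|vy|+\|\zeta\|\,|z|\le\big(1+\sqrt{m+10}/\beta\big)\,|vy| .$$
This proves (F3). ∎

## 4. A multigrid on the manifold

Let $M$ be as in Theorem 1. We may assume it is connected. *Uniform* means depending only on $m$, in an arbitrary way. Uniform constants will affect only $h_m$.

### 4.1 Uniform data

We use the known theorem that $M$ is uniformly bi-Lipschitz homeomorphic to a complex of regular unit simplices [BDG18, Bo]. Apply it to $M$ with distances multiplied by $1/r$, and take barycentric coordinates. For a uniform $A\ge1$ this gives:

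**(P)** For each $0<r\le1$ there is a partition of unity $\chi=(\chi_a)$ with at most $m+1$ nonzero terms at each point and $\|\chi(x)-\chi(y)\|_1\le A\,d(x,y)/r$. It satisfies $\operatorname{supp}\chi_a\subset B(x_a,Ar)$, where the points $x_a$ are $r/A$-separated.

**Lemma 10.** $TM$ has a dual frame for which $n$, $\sup\|\theta\|$, and the moduli of continuity of $\theta$ and $v$ under parallel transport are uniform.

*Proof.* Take (P) at a small uniform scale. By volume comparison, the supports can be coloured with a uniform number $k$ of colours so that intersecting supports have different colours. Given $u\in T_xM$, transport it to $x_a$, express it in a fixed orthonormal basis there, and multiply by $\sqrt{\chi_a(x)}$. Place the result in the summand of $(\mathbb R^m)^k$ indexed by the colour of $a$. Doing this for all $a$ with $\chi_a(x)>0$ gives an isometric embedding $TM\to M\times\mathbb R^{mk}$ with a uniform modulus of continuity. Let $g:M\to\mathrm{Gr}_m(\mathbb R^{mk})$ be its Gauss map.

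Fix a triangulation of the Grassmannian so fine that orthogonal projection between two planes in one simplex shrinks lengths by at most a factor $2$. Take (P) again, at a uniform scale so small that each $g(\operatorname{supp}\chi_a)$ lies in the open star of a vertex $y_a$. Then $g'=\sum\chi_ay_a$ maps into the $m$-skeleton $X$, and $g(x),g'(x)$ lie in a common simplex.

Identify these two planes by the orthogonal factor in the polar decomposition of the projection. Now pull back one fixed dual frame of the tautological bundle over $X$. ∎

Put
$$J=m+1,\qquad D=4\sqrt m,\qquad \eta=\frac{b}{200\,mJ^2}.$$
From now on, multiply all distances in $M$ by $1/\varepsilon$. Rescale the dual frame so that (F1)–(F3) still hold. We take $\varepsilon$ small in terms of $m$. The symbol $o(1)$ denotes a quantity tending to $0$ with $\varepsilon$, uniformly in $M$.

On balls of any uniform radius, the frame is constant up to $o(1)$. The curvature is at most $\varepsilon^2$ in absolute value, so the standard Jacobi field estimates [Ka, BK] give:

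**(E)** In normal coordinates on a ball of uniform radius, each map $\exp_p$ is $o(1)$-close in $C^1$ to $u\mapsto p+u$, with tangent spaces identified by parallel transport. For $m+1$ points $p_i$ in the ball, the centre-of-mass map is smooth and $o(1)$-close in $C^1$ to $\lambda\mapsto\sum\lambda_ip_i$.

Use (P) with $r=\varepsilon AD/\eta$. In the rescaled metric, the points $x_a$ are $1$-separated, $\operatorname{supp}\chi_a\subset B(x_a,L)$ for a uniform $L\ge D$, and
$$\|\chi(x)-\chi(y)\|_1\le\eta\quad\text{whenever }d(x,y)\le D.\tag{1}$$
Put $B_a=\bar B(x_a,3L)$. Each $B_a$ meets a uniformly bounded number of the others. Fix a total order on the indices $a$.

### 4.2 Walls

For each pair $i=(a,s)$ with $\theta_s(x_a)\ne0$, choose an offset $\omega_i\in[0,1]$. On $B_a$ define
$$\ell_i(x)=\theta_s(x_a)\big(\exp_{x_a}^{-1}x\big)+\omega_i .$$
Let $I(x)$ be the set of $i=(a,s)$ with $x\in B_a$ and $\ell_i(x)\in\mathbb Z$. Call $x$ a *node* if $|I(x)|=m$.

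**Lemma 11.** For a uniform $\gamma>0$, the offsets can be chosen so that $|I(x)|\le m$ everywhere and $|\det(d\ell_i(x))_{i\in I(x)}|\ge\gamma$ at every node.

*Proof.* Choose the offsets independently and uniformly. The first condition holds almost surely, because a smooth image of an $m$-manifold in $(\mathbb R/\mathbb Z)^{m+1}$ has measure zero.

Fix a set $I$ of $m$ indices whose balls have a common point. If the second condition fails for $I$, then $(-\omega_i)_{i\in I}$ lies, modulo $\mathbb Z^m$, in the image under $(\ell_i-\omega_i)_{i\in I}$ of the set where the Jacobian has absolute value less than $\gamma$. This map does not depend on the offsets. By the area formula, the probability is at most $\gamma\max_a\operatorname{vol}B_a$. Each such event shares offsets with a uniformly bounded number of others. The local lemma applies for small uniform $\gamma$. ∎

Fix such offsets. By transversality and compactness there are finitely many nodes.

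At a node $x_*$, write $v_i=v_s(x_*)$ for $i=(a,s)\in I(x_*)$. We have $d\ell_i(x_*)=\theta_s(x_*)+o(1)$. Since $\gamma$ and $\sup\|\theta\|$ are uniform, these covectors $\theta_s(x_*)$ are independent and define the same orientation as the $d\ell_i(x_*)$. By (F1) and (F3),
$$\det\big(d\ell_i(v_j)\big)_{i,j\in I(x_*)}>0,\quad\text{and the singular values of }(v_i)_{i\in I(x_*)}\text{ lie in }[b,1].\tag{2}$$
The number $\gamma$ plays no further role.

### 4.3 Rounding

For $x\in B_a$ and $t\in[0,1]$, set
$$p_a(x,t)=\exp_{x_a}\Big(\sum_{s:\ \theta_s(x_a)\ne0}\big(\lfloor\ell_{a,s}(x)+t\rfloor-\omega_{a,s}\big)\,v_s(x_a)\Big).$$
Replacing $\lfloor\ell_{a,s}+t\rfloor$ by $\ell_{a,s}$ would give $x$, by (F1). This replacement changes at most $11m$ coefficients, each by at most $1$. Hence
$$d(p_a(x,t),x)\le\sqrt{11m}+o(1)\le D.\tag{3}$$

We next average the points $p_a$. The weights must be locally constant and never tiny. They should also jump only across walls of grids that carry substantial weight. For given $(x,t)$, we arrange this as follows.

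1. The *leader* is the first $a$ with $x\in B_a$ and $\chi_a(p_a(x,t))\ge1/(2J)$. It exists by (1) and (3), since some $\chi_a(x)\ge1/J$.
2. Evaluate the whole vector $\chi$ at the leader's point $p_a(x,t)$. Replace its entries smaller than $\eta$ by $0$, and normalize the sum to $1$. Call the result $\lambda$.
3. Let $\Phi(x,t)$ be the centre of mass of the points $p_a(x,t)$ with weights $\lambda_a$.

An index can be the leader, or have positive weight, only if $d(x,x_a)\le2L$. So $\Phi$ is well defined, and the boundaries of the $B_a$ have no effect on it. It takes finitely many values. The mass deleted in step 2 is at most $J\eta$, so
$$\lambda_a\in\{0\}\cup[\eta,1],\qquad\|\lambda-\chi(x)\|_1\le2J\eta+\eta\le3J\eta .\tag{4}$$

Fix $x_*\in M$. For $(x,t)$ near $(x_*,0)$, the only relevant integer parts that can vary are those indexed by $I(x_*)$. Put $y_i(x)=\ell_i(x_*)-\ell_i(x)$. There is thus a function $F$ on subsets of $I(x_*)$ such that, near $(x_*,0)$,
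$$\Phi(x,t)=F\big(\{i\in I(x_*):y_i(x)\le t\}\big).\tag{5}$$
At a node, every subset occurs at points arbitrarily near $x_*$. So (3) and (4) hold for each subset, with $x$ replaced by $x_*$.

**Lemma 12.** Let $x_*$ be a node, $S\subset I(x_*)$, and $i\in I(x_*)\setminus S$. Either $F(S\cup\{i\})=F(S)$ or, in normal coordinates at $x_*$,
$$F(S\cup\{i\})-F(S)=\kappa\,(v_i+e)\quad\text{with}\quad\eta\le\kappa\le1,\quad|e|\le\frac b{2\sqrt m}.$$

*Proof.* Let $i=(a,s)$, and use primes for the data of $S\cup\{i\}$. Among the rounded points only $p_a$ changes, and $p'_a-p_a=v_i+o(1)$.

Suppose $\chi_a(x_*)<1/(3J)$. By (1), $a$ is not eligible to be the leader in either state. The leader and its point are therefore unchanged, and $\lambda'=\lambda$. If $\lambda_a=0$, the centre of mass is exactly unchanged. Otherwise $\lambda_a\ge\eta$, and by (E) the centre of mass moves by $\lambda_av_i+o(1)$.

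Suppose instead that $\chi_a(x_*)\ge1/(3J)$. By (1), $\lambda'_a\ge1/(3J)-\eta\ge1/(4J)$. By (E), the displacement is
$$\lambda'_av_i+\sum_{a'}(\lambda'_{a'}-\lambda_{a'})\,p_{a'}+o(1).$$
By (3) and (4), the sum has norm at most $6J\eta D$. Taking $\kappa=\lambda'_a$ gives
$$|e|\le24J^2\eta D+o(1)=0.48\,b/\sqrt m+o(1).\qquad∎$$

## 5. Proof of Theorem 1 and Corollary 2

**The complex.** Cover $M$ by finitely many open sets on which (5) holds, including pairwise disjoint neighbourhoods of the nodes. Choose each node neighbourhood so that $y=(y_i)$ maps it diffeomorphically onto an open cube centred at $0$. Choose $\tau>0$ so small that (5) holds on all these sets for $0\le t\le\tau$, and that all the cubes contain $[0,\tau]^m$. The size of $\tau$ will not matter.

Let $\mu(x)$ be the probability distribution of $\Phi(x,t)$ for $t$ uniform in $[0,\tau]$. By (5), $\mu$ is continuous. The subset in (5) increases with $t$, so $\mu(x)$ has at most $|I(x_*)|+1\le m+1$ atoms.

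The supports of the measures $\mu(x)$ generate a finite simplicial complex $K'$ of dimension at most $m$, and $\mu$ is a continuous map $M\to|K'|$. Let $K$ consist of the $m$-simplices of $K'$ and their faces. Let $H:|K'|\to M$ be the centre-of-mass map. By (3) and (E), $H$ is well defined and $H\mu$ moves points by at most $\sqrt{11m}+o(1)\le D$.

**The simplices.** If $\mu(x)$ has $m+1$ atoms, then $x$ lies in a node neighbourhood, in a region of the form
$$0<y_{i_1}<\dots<y_{i_m}<\tau .$$
Its atoms are the points $q_k=F(\{i_1,\dots,i_k\})$, $0\le k\le m$. Call such a region a *chamber* when these points are distinct. The masses of the atoms are the successive gaps in the displayed sequence, divided by $\tau$. So $\mu$ maps each chamber diffeomorphically onto an open $m$-simplex. Every $m$-simplex arises in this way.

For a chamber, Lemma 12 shows that the matrix with columns $q_k-q_{k-1}$ has the form
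$$(V+R)\operatorname{diag}(\kappa_k),\qquad V=(v_{i_1},\dots,v_{i_m}),\qquad\|R\|\le b/2 .$$
By (2), its singular values lie in $[\eta b/2,\,3/2]$, and its determinant has the sign of $\det V$.

For a regular unit simplex, the Gram matrix of the corresponding edges is tridiagonal, with entries $-\frac12,1,-\frac12$. Its eigenvalues are $1-\cos(k\pi/J)$ for $1\le k\le m$, and they lie in $[J^{-2},2]$. So the affine map from the regular unit simplex to $[q_0,\dots,q_m]$ has singular values in $[\eta b/(2\sqrt2),\,3J/2]$. By (E),
$$H\text{ embeds each }m\text{-simplex smoothly, and }dH\text{ has singular values in }[\eta b/3,\,2J].\tag{6}$$

On a chamber, the affine mean of $\mu(x)$ is $q_0+\sum_k(1-y_{i_k}/\tau)(q_k-q_{k-1})$. Its derivative is
$$\tau^{-1}\sum_k(q_k-q_{k-1})\,d\ell_{i_k}.$$
The determinant is positive at the node, by (2). It is positive throughout the chamber, because $y$ is a chart on a connected set. By (E), the Jacobian of $H\mu$ is also positive on every chamber.

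**Generic points are covered once.** Call $z\in M$ *generic* if it is not in the image under $H$ of the $(m-1)$-skeleton of $K'$. Generic points form an open dense set. All preimages of a generic $z$ under $H\mu$ lie in chambers and in $\bar B(z,D)$, and each has local degree $+1$.

On $\bar B(z,2D)$, the map $H\mu$ is homotopic to the identity along short geodesics, and this homotopy avoids $z$ on the boundary. The local degrees therefore sum to $1$. So $z$ has exactly one preimage.

It follows that every generic point lies in the image of exactly one $m$-simplex, and that every $m$-simplex comes from exactly one chamber. By compactness, $H:|K|\to M$ is onto.

**Injectivity.** Use coefficients in $\mathbb F_2$. Since $\dim K'=m$, the class $\mu_*[M]\in H_m(K')$ is a simplicial cycle. Its coefficient on an $m$-simplex is the number of chambers over that simplex, which is $1$. So the sum of all $m$-simplices is a cycle.

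For $w\in|K|$, let $Z_w$ be the sum of the closed $m$-simplices containing $w$. An $(m-1)$-simplex containing $w$ has the same coefficient in $\partial Z_w$ as in the boundary of the whole cycle, namely $0$. Thus $\partial Z_w$ consists of faces that do not contain $w$, of simplices that do. Since $H$ is injective on each simplex, $H(w)\notin H(|\partial Z_w|)$.

The mod $2$ degree of $H(Z_w)$ is therefore constant near $H(w)$. At a generic point it is the number of simplices of $Z_w$ covering that point, which is $0$ or $1$. By (6), it equals $1$ at some generic points arbitrarily near $H(w)$. Hence $H(Z_w)$ covers all generic points near $H(w)$.

Suppose $H(w)=H(w')$ with $w\ne w'$. No simplex contains both points, so $Z_w$ and $Z_{w'}$ have no $m$-simplex in common. Generic points near $H(w)$ would then be covered twice, a contradiction. So $H:|K|\to M$ is a homeomorphism.

**The bounds.** Return to the original metric, and give the simplices edge length $h=2J\varepsilon$. By (6), the singular values of $dH$ are at most $1$ and at least
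$$\frac{\eta b}{6J}=\frac{b^2}{1200\,mJ^3}\ge c\,m^{-7}.$$
By (E), the same bounds hold for the affine map onto the simplex spanned by the vertices, in normal coordinates at any one of them. A regular unit simplex has altitudes at least $1/\sqrt2$. Hence the thickness is at least $c\,m^{-8}$, after adjusting $c$. Faces are at least as thick. Every smallness condition on $\varepsilon$ depended only on $m$. This proves Theorem 1. ∎

For Corollary 2, replace $H$ by the affine map $|K'|\to\mathbb R^q$ followed by nearest-point projection to $M$. As $\varepsilon\to0$, the rescaled submanifold converges smoothly to its tangent planes on bounded balls. So this map satisfies the same $C^1$ estimate as in (E), and the argument of this section applies to it unchanged. Since the composite is injective on $|K|$, so is the affine map. ∎

## 6. Proof of Theorem 3

As in [BDG15], we use the local lemma. That proof takes a union bound over all nearby $(m+2)$-tuples. We avoid this by using the fact that the ball is empty, together with exponentially distributed perturbations, in the spirit of the exponential shifts of [MPX].

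Put
$$N=(7/\rho)^m,\qquad a=40m/\rho^2,\qquad\delta=\frac1{8N(112a)^{m+2}} .$$
Then $\delta\ge(\rho/m)^{Cm}$, so it suffices to prove the assertion for this $\delta$. By packing, a closed ball of radius $12$ contains at most $N$ points of $P$.

Let $p'=p+Y_p$, where the $Y_p$ are independent with density proportional to $e^{-a|y|}$. Since $\mathbb E\,e^{a|Y_p|/2}=2^m$,
$$\mathbb P(|Y_p|>\rho)\le2^me^{-20m/\rho}\le\frac1{8N}.$$

Let $P_p=P\cap\bar B(p,6)$. Fix $x\in\mathbb R^m$ and $r\ge\rho/2$. Let $A_p(x,r)$ be the event that no perturbed point of $P_p$ lies in $B(x,r)$, while at least $m+2$ of them lie in $B(x,r+4\delta)$.

For $u\in P_p$, put $q_u=\mathbb P(u'\in B(x,r))$. Dilation about $x$ gives
$$\mathbb P\big(u'\in B(x,r+4\delta)\big)\le(1+4\delta/r)^me^{4a\delta}q_u\le e^{8a\delta}q_u\le(1+16a\delta)\,q_u .$$
So $u'$ lies in the shell between the two balls with probability at most $16a\delta\,q_u$. Therefore
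$$\mathbb P(A_p(x,r))\le(16a\delta)^{m+2}\sum_{\substack{T\subset P_p\\|T|=m+2}}\ \prod_{u\in T}q_u\prod_{u\in P_p\setminus T}(1-q_u)\le(16a\delta)^{m+2}.$$
The last inequality holds because the sum is the probability that exactly $m+2$ of the points fall in $B(x,r)$.

Let $x$ range over a $\delta$-dense subset of $\bar B(p,3)$ with at most $(7/\delta)^m$ points. Let $r$ range over $\delta\mathbb Z\cap[\rho/2,2]$. Let $A_p$ be the union of these events $A_p(x,r)$ and the event $|Y_p|>\rho$. Then
$$\mathbb P(A_p)\le(7/\delta)^{m+1}(16a\delta)^{m+2}+\frac1{8N}\le\frac1{4N}.$$
The events $A_p$ and $A_u$ share variables only if $|p-u|\le12$. By the local lemma, all of them can be avoided.

Fix such an outcome. Then $P'$ is a $\rho$-perturbation of $P$ and is $2\rho$-separated. Suppose $r_0\le2$, the ball $B(x_0,r_0)$ misses $P'$, and $\bar B(x_0,r_0+\delta)$ contains $m+2$ points of $P'$. Separation gives $r_0+\delta\ge\rho$. If $p'$ is one of these points, then $x_0\in\bar B(p,3)$, and all of them come from $P_p$.

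Choose $x$ in the dense subset within $\delta$ of $x_0$, and $r\in\delta\mathbb Z$ with $r_0-2\delta<r\le r_0-\delta$. Then $\rho/2\le r\le2$, and
$$B(x,r)\subset B(x_0,r_0),\qquad\bar B(x_0,r_0+\delta)\subset B(x,r+4\delta).$$
Thus $A_p(x,r)$ occurs, a contradiction. ∎
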